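\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Solid von Neumann algebras of arithmetic groups that are not bi-exact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Pj}{{\mathbb P}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}
\begin{abstract}
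We show that $(\Z^2\oplus\Q^n)\rtimes\SL(2,\Z)$ has a solid von Neumann
algebra for every $n\geq3$, as does $\Z^{3d}\rtimes\G$ for an arithmetic
Fuchsian group $\G$ defined over a field of degree $d\geq2$.
None of these groups is bi-exact.
The new tool is a central limit argument for almost equivariant
spectral measures.
\end{abstract}
\maketitle

\section{Introduction}
Let $\SL(2,\Z)$ act on $\Z^n$ and $\Q^n$, regarded as the binary forms
of degree $n-1$ with integral and rational coefficients.
A finite von Neumann algebra is \emph{solid} when the relative commutant
of each diffuse subalgebra is amenable. This property passes to subalgebras.
Ozawa \cite{example} showed that
$\LL(\Z^2\rtimes\SL(2,\Z))\cong L^\infty(\T^2)\rtimes\SL(2,\Z)$ is solid,
and Jolissaint \cite{jol} recently extended this to $\Z^n$.
Both show that the group is bi-exact and then apply \cite{solid}.
Our theorem contains their solidity results and goes beyond bi-exactness.

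\begin{thm*}
The group von Neumann algebra $\LL(\Lambda\rtimes\G)$ is solid
in each of the following cases.
\begin{enumerate}
\item $\G=\SL(2,\Z)$, and $\Lambda$ is a finite direct sum of modules
of the form $\Z^2$ or $\Q^n$ with $n\geq3$.
\item $\G=\SO(q,\OO_F)$, where $q$ is a non-degenerate ternary quadratic
form over a totally real number field $F$, indefinite at exactly one
real place, and $\Lambda$ is a finite-dimensional representation over $F$
of the algebraic group $\SO(q)$ with no non-zero fixed vector.
\item $\G$ is a subgroup of $\SL(2,\Z)$ with critical exponent
at most $1/2$, and $\Lambda=\Q^2$.
\end{enumerate}
\end{thm*}

The groups in (2) represent all commensurability classes of arithmetic
Fuchsian groups, and the condition on fixed vectors is clearly necessary.
Taking $\OO_F^3\subset F^3$ and $d=[F:\Q]$, we get a solid algebra
$\LL(\OO_F^3\rtimes\G)\cong L^\infty(\T^{3d})\rtimes\G$.
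We check at the end of the paper that $\OO_F^3\rtimes\G$ is not bi-exact
when $d\geq2$, and that neither is $\Q^n\rtimes\SL(2,\Z)$.
The first non-bi-exact groups with solid von Neumann algebras were found
very recently by Wang \cite{wang}. They are generalized wreath products
or non-exact groups. By contrast, $\OO_F^3\rtimes\G$ is a finitely
presented subgroup of $\GL(3d+1,\Z)$, and we know of no earlier example
that is linear in characteristic zero.
We have not been able to decide the case of $\Q^2\rtimes\SL(2,\Z)$,
for which condition (A2) below fails.

To prove the Theorem, we write the dual of $\Lambda$ as a quotient of the
product of a vector space and a group on which $\G$ acts isometrically.
For a countable group $\G$, let $\PP(\G)\subset\ell_1(\G)$ be the set of
probability measures. A compact $\G$-space $Z$ is \emph{amenable} if there
are continuous maps $\mu_n\colon Z\to\PP(\G)$ with
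$\sup_z\|\mu_n(gz)-g\mu_n(z)\|\to0$ for each $g\in\G$; see \cite{bo}.

\begin{defn}
Let $\G$ act linearly on a Euclidean space $V$ of dimension at least $2$.
Let it act on a locally compact abelian group $Y$ by automorphisms that
preserve a proper, translation-invariant, compatible metric.
Let $L\subset V\times Y$ be a $\G$-invariant cocompact lattice that
projects injectively to $V$ and densely to $Y$.
We call the compact group $(V\times Y)/L$ \emph{admissible} if
\begin{itemize}
\item[(A1)] the $\G$-space $\Gr(V)$ of non-zero proper subspaces
of $V$ is amenable;
\item[(A2)] either $Y=0$, or $\sum_{g\in\G}J(g)^{-1}\|g\|^{-t}<\infty$
for every $t>0$.
\end{itemize}
Here $\|g\|$ is the norm of $g$ on $V$, and $J(g)$ is the product of
those singular values of $g$ on $V$ that exceed $1$.
\end{defn}

The tori in \cite{example,jol} have $Y=0$.
The following proposition, which gives solid ergodicity in the sense of
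Chifan and Ioana \cite{ci}, is the main step.

\begin{prop*}
Let $X$ be a finite product of admissible groups. Then
$Q'\cap(L^\infty(X)\rtimes\G)$ is amenable for every diffuse
von Neumann subalgebra $Q\subset L^\infty(X)$.
\end{prop*}

The projective argument of \cite{example}, in the form that Ioana
\cite{ioana} used for subequivalence relations, controls $Q$ only in the
direction of $V$ (Lemma~\ref{cont}). In the direction of $Y$ we localize
$Q$ and take tensor powers. We show that the resulting spectral measures
approach Haar measure (Lemma~\ref{key}).
This is akin to the stiffness theorem of \cite{bflm}, and the use of the
central limit theorem to smooth convolution powers comes from
Hochman \cite{hochman}. The proof ends with the argument of
Cowling, Haagerup and Howe \cite{chh} on almost square-summable coefficients.

\section{Proof of Proposition}
Write $X=\prod_i(V_i\times Y_i)/L_i=(V\times Y)/L$, where $V$, $Y$ and $L$
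now denote the products. Haar measures are written $|\cdot|$, and they are
$\G$-invariant. Let $M=L^\infty(X)\rtimes\G$, with canonical unitaries $u_g$.
The algebra $Q$ is generated by a Borel function $b\colon X\to[0,1]$
whose distribution has no atoms. Put
\[
E_g=\{x\in X: b(gx)=b(x)\}.
\]
Comparing Fourier coefficients shows that $P=Q'\cap M$ is generated by the
partial isometries $u_g1_E$ with $E\subset E_g$.

Call a Borel set $U\subset X$ \emph{invariant} if $g(U\cap E_g)\subset U$
up to null sets for all $g$. A sequence of measure-valued maps $\theta_n$
on $U$ is \emph{almost equivariant} if, for each $g$, the total variation
norm $\|\theta_n(gx)-g\theta_n(x)\|$ tends to $0$ in measure on $U\cap E_g$.
Call $U$ \emph{amenable} if there is such a sequence with values in $\PP(\G)$.

If $X$ is amenable in this sense, then so is $P$. Indeed, the $\theta_n$
define states on the injective algebra
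$L^\infty(X\times\G)\rtimes\G\supset M$ that extend the trace of $M$.
Any limit point commutes with the elements $u_g1_E$, hence with $P$,
and so yields a conditional expectation onto $P$.
Countable unions of amenable sets are amenable, so there is a largest
amenable set up to null sets. We suppose that its complement $U_0$ is
not null, and we seek a contradiction.

Limits will be taken as follows. Let $\theta_n\colon X\to S$ be measurable
maps into a compact metrizable space. Along a subsequence, the laws of
$(x,(\theta_n(gx))_{g\in\G})$ converge to a $\G$-invariant probability
measure on $\tilde X=X\times S^\G$. We call the coordinate
$\theta\colon\tilde X\to S$ at $g=1$ the \emph{limit} of $\theta_n$.
All these laws have the same marginal on $X$. Hence a closed condition
that holds asymptotically in measure on a Borel set $E\subset X$ holds
for the limit almost everywhere above $E$.

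\begin{lem}\label{none}
Let $Z$ be an amenable compact metrizable $\G$-space, and let
$\tilde X\to X$ be a probability measure preserving extension.
Let $\beta$ be a measurable map from the part of $\tilde X$ above $U_0$
to the positive measures on $Z$ of mass at most $1$.
If $\beta(g\tilde x)=g\beta(\tilde x)$ almost everywhere above
$U_0\cap E_g$ for all $g$, then $\beta=0$ almost everywhere.
\end{lem}
\begin{proof}
Integrating over the fibers, we may assume $\tilde X=X$.
The set $\{\beta\neq0\}$ is invariant, and the maps
$x\mapsto\|\beta(x)\|^{-1}\int_Z\mu_n\,d\beta(x)$ show that it is amenable.
It lies in $U_0$, so it is null.
\end{proof}

By (A1), the lemma applies to $\Gr(V_i)$, $\Pj(V_i)$ and $\Pj(V_i^*)$.

\begin{lem}\label{cont}
We have $|\{x\in U_0: b(x+w)\neq b(x)\}|\to0$ as $w\to0$ in $V$.
\end{lem}
\begin{proof}
Put $e_t=1_{U_0}\exp(\sqrt{-1}\,tb)$ for $t\in\R$. Fix $i$, and let
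$p\colon\widehat X\to V_i^*$ be dual to $V_i\to X$. We claim that
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_t\sum_{|p(\lambda)|\geq R}|\hat e_t(\lambda)|^2=0.
\end{equation}
Otherwise there are $R_n\to\infty$ and $t_n$ along which the sum stays
above some $c>0$. Write $v_n=e_{t_n}$.
Take a continuous $\alpha\colon[-\infty,\infty)\to[0,1]$ that is $0$ up to
$1/2$ and $1$ from $1$ on. For $\p\in C(\Pj(V_i^*))$, let $D_n(\p)$ be
the Fourier multiplier on $L^2(X)$ with symbol
\[
\lambda\mapsto\alpha\bigl(\log|p(\lambda)|/\log R_n\bigr)\,\p([p(\lambda)]).
\]
A fixed translation of $\lambda$ changes this symbol by a uniformly small
amount when $n$ is large, and $\log|gp|-\log|p|$ is bounded for fixed $g$.
Therefore $\|[D_n(\p),h]\|\to0$ for $h\in C(X)$, and
$\|gD_n(\p)g^{-1}-D_n(g\p)\|\to0$.
Along a subsequence we obtain a positive measure $\nu$ on
$X\times\Pj(V_i^*)$ with
\[
\nu(|h|^2\otimes\p)=\lim_n\ip{D_n(\p)hv_n,hv_n}\qquad(h\in C(X)).
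\]
Its mass is at least $c$. Since $|v_n|=1_{U_0}$, its marginal on $X$ is
at most $1_{U_0}\,dx$, and the formula extends by $L^2$-continuity to
$h\in L^\infty(X)$. For $E\subset U_0\cap E_g$ we have
$g(1_Ev_n)=1_{gE}v_n$, whence $\nu(1_{gE}\otimes g\p)=\nu(1_E\otimes\p)$.
The disintegration of $\nu$ over $X$ now contradicts Lemma~\ref{none}.

Applying \eqref{tight} for every $i$, we get
$\sup_t\|e_t(\cdot+w)-e_t\|_2\to0$ as $w\to0$.
If $x\in U_0$ and $b(x+w)\neq b(x)$, then the mean of
$|e_t(x+w)-e_t(x)|^2$ over $t\in\R$ is at least $1$. The lemma follows.
\end{proof}

\begin{lem}\label{thin}
After renumbering the factors, there is a non-null invariant set
$U\subset U_0$ such that $\{v\in Y_1: b(x+v)=b(x)\}$ is null in $Y_1$
for every $x\in U$.
\end{lem}
\begin{proof}
Let $H$ be a product of some of the groups $V,Y_1,Y_2,\ldots$.
Call $x$ \emph{$H$-thick} if $|\{h\in H: b(x+h)=b(x)\}|>0$.
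For any Borel set $E$, almost every $H$-thick $x\in E$ satisfies
\begin{equation}\label{thick}
|\{h\in H: x+h\in E,\ b(x+h)=b(x)\}|>0.
\end{equation}
Indeed, on an $H$-orbit only countably many level sets of $b$ have positive
measure, and the exceptional points meet each of them in a null set.
So the exceptional set is null by Fubini's theorem.

Taking $E=E_g$ in \eqref{thick} shows that the set of $H$-thick points is
invariant. It also follows from \eqref{thick} that if almost all points of
$U_0$ are both $H$-thick and $H'$-thick, then almost all are
$(H\times H')$-thick. By Lemma~\ref{cont}, almost all points of $U_0$ are
$V$-thick. They cannot also be $Y_i$-thick for every $i$, since then the
distribution of $b$ would have an atom. So we may take for $U$ the set of
points of $U_0$ that are not $Y_i$-thick, for a suitable $i$.
\end{proof}

In particular $Y_1\neq0$, so the series in (A2) converges for $V_1$.
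We will reach a contradiction by showing that $U$ is amenable.

Identify $X$ with a bounded Borel fundamental domain
$\Omega=\prod_i\Omega_i\subset V\times Y$ for $L$, normalize $|\Omega|=1$,
and write $x=(x_V,x_Y)$. We regard $b$ and $U$ as $L$-periodic on $V\times Y$.
For $g\in\G$ and $x\in\Omega$, let $\gamma(g,x)\in L\rtimes\G$ be the affine
map $z\mapsto gz+a$ that sends $x$ into $\Omega$. This is a cocycle.
Through its affine action on $Y$, the group $L\rtimes\G$ acts unitarily on
\[
\HH=L^2(Y\times[0,1])\otimes L^2(Y),
\]
where $[0,1]$ carries the \emph{counting} measure.
Let $B_r$ be the $r$-ball about $0$ in $Y$. For $x\in U$, let $F^r_x$ and
$\chi^r_x$ be the $L^2$-normalized indicator functions of
\[
\{(y,b(x_V,y)): y\in x_Y+B_r,\ (x_V,y)\in U\}
\quad\text{and}\quad x_Y+B_r.
\]
These are defined for almost every $x\in U$.
Put $f^r_x=F^r_x\otimes\chi^r_x$.

Let $T=\widehat{L_1}$, with Haar probability measure $\omega$.
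Let $j\colon V_1^*\times\widehat{Y_1}\to T$ be the restriction map, which is
onto and has discrete kernel. In convolutions we transport measures to $T$
by $j$. Denote by $\tau^r_x$ the spectral measure of $f^r_x$ for the
action of $L_1$.

\begin{lem}\label{vec}
\begin{enumerate}
\item For fixed $r$, the map $x\mapsto f^r_x$ is a limit in measure of
measurable maps with finite range.
\item For each $g$, $\|\gamma(g,x)f^r_x-f^r_{gx}\|\to0$ in measure on
$U\cap E_g$ as $r\to0$.
\item We have $\tau^r_x=\sigma*\kappa$, where $\kappa$ is absolutely
continuous on $\widehat{Y_1}$ and $\sigma$ vanishes on every coset of
$j(\widehat{Y_1})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a compact $C\subset Y$ containing all the balls $x_Y+B_r$.
For $w\in V$, let $\Phi_w$ be the indicator of the graph of $b(w,\cdot)$
over $\{y\in C:(w,y)\in U\}$. By Lemma~\ref{cont} and the continuity of
translation in $L^1(X)$,
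\[
\int_D\|\Phi_{w+w'}-\Phi_w\|^2\,dw\to0\quad\text{as }w'\to0
\]
for bounded $D\subset V$. Cut $D$ into small cubes and use Fubini's theorem
to choose a good point in each. This approximates $w\mapsto\Phi_w$ by step
functions. Restricting $\Phi_{x_V}$ to $x_Y+B_r$, normalizing and tensoring
with $\chi^r_x$ all preserve approximability.

(2) We have $\gamma(g,x)\chi^r_x=\chi^r_{gx}$. Since $B_r$ is $\G$-invariant,
\[
\ip{\gamma(g,x)F^r_x,F^r_{gx}}\geq
|\{v\in B_r: x+v\in U\cap E_g\}|/|B_r|.
\]
The right side tends to $1$ in measure on $U\cap E_g$.

(3) Let $\sigma$ and $\kappa$ be the spectral measures of $F=F^r_x$ for
$L_1$ and of $\chi^r_x$ for $Y_1$. Then $\tau^r_x=\sigma*\kappa$, and
$\kappa$ is absolutely continuous.
The group $Y_1$ acts, discontinuously, on $L^2(Y\times[0,1])$.
By Lemma~\ref{thin} and Fubini's theorem, $c(v)=\ip{vF,F}\geq0$ vanishes for
almost every $v\in Y_1$. Replacing $b$ by its first $N$ binary digits in the
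definition of $F$ gives continuous functions $c_N$ that decrease to $c$.

Let $C\subset\widehat{Y_1}$ be compact. Choose an open neighborhood $O$ of
$0$ in $Y_1$ on which all characters in $C$ have real part at least $1/2$.
Given $R\geq2$, choose $v_1,\ldots,v_R\in O$ whose differences lie in
$\{c=0\}$, and then $N$ such that $c_N<1/R$ at these differences.
Since $L_1$ is dense in $Y_1$, there are $a_1,\ldots,a_R\in L_1$ with
$Y_1$-components in $O$ and $\ip{a_\alpha F,a_\beta F}<1/R$ for
$\alpha\neq\beta$. For every $k\in T$ we then have
\[
\tfrac14\,\sigma(k+j(C))\leq
\Bigl\|\frac1R\sum_\alpha\overline{k(a_\alpha)}\,a_\alpha F\Bigr\|^2
\leq\frac2R.
\]
Letting $R\to\infty$ and exhausting $\widehat{Y_1}$ proves (3).
\end{proof}

Take $r_n\to0$. By Lemma~\ref{vec}(2), we can let $m_n\to\infty$ so slowly
that the vectors $\xi^n_x=(f^{r_n}_x)^{\otimes m_n}$ satisfy
\begin{equation}\label{ae}
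\|\gamma(g,x)\xi^n_x-\xi^n_{gx}\|\to0
\quad\text{in measure on }U\cap E_g\text{, for all }g.
\end{equation}
Write $\tau^n_x=\tau^{r_n}_x$. The spectral measure of $\xi^n_x$ is
$(\tau^n_x)^{*m_n}$. An affine map with linear part $g$ moves spectral
measures by $g$, so both $\tau^n_x$ and $(\tau^n_x)^{*m_n}$ are almost
equivariant.

\begin{lem}\label{key}
Along a subsequence, $\|(\tau^n_x)^{*m_n}-\omega\|\to0$ in measure on $U$.
\end{lem}
\begin{proof}
In this proof $V,Y,L$ stand for $V_1,Y_1,L_1$. Let $G_n$ be the centered
Gaussian measure on $V^*$ with covariance $s_n^2m_n^{3/4}I$, and put
\[
\rho^n_x=(\tau^n_x)^{*m_n}*G_n.
\]
The norm of measures is weakly lower semicontinuous. So we can choose
$s_n>0$ so small that
\[
\int_U\|(\tau^n_x)^{*m_n}-\omega\|\,dx\leq
\int_U\|\rho^n_x-\omega\|\,dx+\frac1n.
\]
It now suffices to prove that $\rho^n_x\to\omega$.

\emph{Step 1: a noisy observation.}
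Let $\tau$ be a probability measure on $T$, and let $B\subset V^*$ be an
ellipsoid or a cube. Take independent random variables $k$ with law $\tau$
and $z$ uniform on $B$, and put $o=k+j(z)$.
Let $(\bar k,\bar z)$ be a conditionally independent copy of $(k,z)$ given
$o$, and let $\nu(\tau,B)$ be the law of $\Delta=z-\bar z$.
Let $\Sigma(\tau,B)$ be the expected conditional covariance of $z$ given $o$.
This is the quadratic form
\[
\Sigma(\tau,B)(w)=\tfrac12\,\mathbf E\ip{w,\Delta}^2
=\min_{h\colon T\to\R}\mathbf E\,|\ip{w,z}-h(o)|^2\qquad(w\in V).
\]
We need four facts.

(a) We have $\nu(g\tau,gB)=g\nu(\tau,B)$ and
$\|\nu(\tau,B)-\nu(\tau',B)\|\leq3\|\tau-\tau'\|$.
For the inequality, note that the joint laws of $(z,o)$ differ by at most
$\|\tau-\tau'\|$, so the conditional laws given $o$ differ on average by at
most $2\|\tau-\tau'\|$.

(b) If $B'\subset B$, then $\Sigma(\tau,B')\leq(|B|/|B'|)\,\Sigma(\tau,B)$.
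This follows from the minimum formula, since the joint laws of $(z,o)$
satisfy the same inequality.

(c) Let $B$ be an ellipsoid, $C$ a cube of side $\e<1$, and $s>0$. Then
\[
\|\nu(\tau,sB)-\nu(\tau,sC)\|
=O_B\bigl(\e+\e^{-4}s^{-2}\operatorname{tr}\Sigma(\tau,sB)\bigr).
\]
To see this, tile $V^*$ by translates of $sC$, and resample $\bar z$ from the
conditional law of $z$ given both $o$ and the tile containing $z$.
The law of $(z,\bar z)$ changes by twice the probability that $z$ and the
original $\bar z$ lie in different tiles. This event requires that
$|\Delta|>\e^2s$, or that $z$ be within $\e^2s$ of the boundary of its tile.
Its probability is therefore bounded as stated, by Chebyshev's inequality.
Given any tile contained in $sB$, the new difference has law $\nu(\tau,sC)$.
The remaining tiles have total probability $O_B(\e)$.

(d) If $\tau=\sigma*\kappa$ is as in Lemma~\ref{vec}(3), then $\Delta\neq0$
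almost surely. Indeed, write $k=k_0+j(\eta)$, with $k_0$ and $\eta$
independent of laws $\sigma$ and $\kappa$. Given $k_0$, the law of $o$ is
absolutely continuous. Hence the law of $k_0$ given $o$ is absolutely
continuous with respect to $\sigma$. So $\bar k_0-k_0\notin j(\widehat Y)$
almost surely, which excludes $\Delta=0$.

\emph{Step 2: non-degeneracy.}
Let $B_0$ be the unit ball of $V^*$, and let $\mathcal B$ be the countable
family of ellipsoids $tgB_0$ with $t\in\Q_{>0}$ and $g\in\G$.
For $B\in\mathcal B$, consider the forms $s_n^{-2}\Sigma(\tau^n_x,s_nB)$ and
the images of $\nu(\tau^n_x,s_nB)$ in $\Pj(V^*)$. The latter are probability
measures by (d). Pass to joint limits $\Sigma_B(\tilde x)$ and
$\beta_B(\tilde x)$, defined above $U$. By (a),
\[
\Sigma_{gB}(g\tilde x)=g\Sigma_B(\tilde x)\quad\text{and}\quad
\beta_{gB}(g\tilde x)=g\beta_B(\tilde x)\quad\text{above }U\cap E_g.
\]
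By (b), $\ker\Sigma_B$ grows as $B$ shrinks. Thus
$N(\tilde x)=\bigcup_B\ker\Sigma_B(\tilde x)$ is a subspace of $V$, it equals
$\ker\Sigma_B(\tilde x)$ for all small $B$, and it is equivariant.
Lemma~\ref{none}, applied to the point mass at $N(\tilde x)$, shows that
$N(\tilde x)$ is almost everywhere $0$ or $V$.

Where $N(\tilde x)=V$, fact (c) with $\e\to0$ shows that $\beta_B(\tilde x)$
is the same for all $B$ with $\Sigma_B(\tilde x)=0$. This common value is an
equivariant probability measure on $\Pj(V^*)$. So this case is null as well,
by Lemma~\ref{none}.

Hence $\Sigma_{B_0}$ is positive definite almost everywhere above $U$.
Put $\Sigma^n_x=s_n^{-2}\Sigma(\tau^n_x,s_nB_0)$. Along our subsequence,
\begin{equation}\label{nondeg}
\lim_{c\to0}\ \limsup_{n}\,|\{x\in U:\Sigma^n_x\not\geq cI\}|=0.
\end{equation}

\emph{Step 3: the central limit theorem.}
Fix $g$, and abbreviate $m=m_n$, $s=s_n$ and $\tau=\tau^n_x$. We claim that
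\begin{equation}\label{clt}
\|\tau^{*m}*G_n-\tau^{*m}*gG_n\|\to0\quad\text{in measure on }U.
\end{equation}
Take $m$ independent copies $(k_i,z_i,o_i)$ of the variables of Step 1,
with $B=sB_0$, and condition on all the $o_i$. Then
$\sum k_i=\sum o_i-j(\sum z_i)$, and the $z_i$ are independent and bounded
by $s$. It suffices to compare the convolutions of the conditional law of
$\sum z_i$ with $G_n$ and with $gG_n$.

Following Lindeberg, replace the $z_i$ one at a time by Gaussian variables
with the same conditional mean and covariance. The third derivatives of the
densities of $G_n$ and $gG_n$ have $L^1$-norm $O_g(s^{-3}m^{-9/8})$.
By Taylor's formula, each replacement costs $O_g(m^{-9/8})$ in total
variation, so the total cost is $O_g(m^{-1/8})$.
We are left with two Gaussian measures with the same mean and with covariances
\[
ms^2(\Sigma'+m^{-1/4}I)\quad\text{and}\quad ms^2(\Sigma'+m^{-1/4}gg^{\rm t}).
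\]
Here $\Sigma'$ is an average of $m$ independent, uniformly bounded matrices
with mean $\Sigma^n_x$. By Chebyshev's inequality and \eqref{nondeg}, the
distance between these two Gaussians tends to $0$ in probability.
This proves \eqref{clt}.

\emph{Step 4: conclusion.}
We have $g\rho^n_x=g((\tau^n_x)^{*m_n})*gG_n$, so \eqref{clt} shows that
$\rho^n_x$ is almost equivariant. It is absolutely continuous, since it has
$G_n*\kappa$ as a convolution factor. Let $h^n_x\in L^2(T)$ be the square
root of its density. Then
$\|gh^n_x-h^n_{gx}\|_2^2\leq\|g\rho^n_x-\rho^n_{gx}\|$.
As $L$ embeds in $V$, the measures
\[
\sum_{a\in L\setminus\{0\}}|\hat h^n_x(a)|^2\,\delta_{[a_V]}
\]
on $\Pj(V)$ are well defined, and they are almost equivariant.
Their limit is $0$ by Lemma~\ref{none}. Thus $h^n_x\to1$ in $L^2(T)$,
and $\rho^n_x\to\omega$, in measure on $U$.
\end{proof}

We now modify the vectors $\xi^n_x$. By Lemma~\ref{vec}(1), we may assume
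that $x\mapsto\xi^n_x$ has finite range. For each value, with spectral
measure $\tau$, apply the spectral projection of the set where $\tau$ is
absolutely continuous with density at most $2$. This removes squared norm
at most $2\|\tau-\omega\|$. Put $\xi^n_x=0$ for $x\notin U$.
By Lemma~\ref{key}, the new vectors still satisfy \eqref{ae}, their norms
are at most $1$ and tend to $1$ in measure on $U$, and their spectral
measures are at most $2\omega$.

Fix $n$, omit it from the notation, and put
\[
\phi_g(x)=\ip{\gamma(g,x)\xi_x,\xi_{gx}}.
\]
Let $S$ be the range of $\xi$. Write $a\in L$ as $(a_1,a')$ with
$a_1\in L_1$, and write $\Omega=\Omega_1\times\Omega'$. Then
\[
\|\phi_g\|_2^2\leq\sum_{\eta,\eta'\in S}\ \sum_{a\in L}
|\ip{(a,g)\eta,\eta'}|^2\,
|\Omega_1\cap(a_1,g)^{-1}\Omega_1|\,|\Omega'\cap(a',g)^{-1}\Omega'|.
\]
The $V_1$-projection of $\Omega_1\cap(a_1,g)^{-1}\Omega_1$ lies in a
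translate of $D\cap g^{-1}D$ for a fixed ball $D$. So the middle factor is
$O(1/J(g))$, uniformly in $a_1$, where $J$ is computed on $V_1$.
The spectral measure of $\eta'$ is at most $2\omega$, so the Gram matrix of
its $L_1$-translates has norm at most $2$. Hence, for fixed $a'$, the first
factor sums to at most $2$ over $a_1$. The last factor sums to $|\Omega'|$
over $a'$. Therefore
\begin{equation}\label{decay}
\|\phi_g\|_2^2=O(1/J(g)).
\end{equation}

The algebraic crossed product of $L^\infty(X)$ by $\G$ acts on
$L^2(X;\HH^{\otimes m})$, with $(u_g\eta)(gx)=\gamma(g,x)\eta(x)$.
The vector $\xi$ defines a positive functional $\psi$ with $\psi(1)\leq1$
and $\psi(u_gh)=\int h\phi_g$. Suppose that $y$ is supported on
$\{g:\|g\|\leq R\}$, the norm being taken on $V_1$.
By \eqref{decay}, (A2) and the Cauchy--Schwarz inequality,
$|\psi(y)|\leq C_tR^t\|y\|_2$ for every $t>0$.
For arbitrary $y$, let $y^*y$ be supported on $\{\|g\|\leq R\}$. Then
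\[
\psi(y^*y)\leq\psi((y^*y)^N)^{1/N}\leq C_t^{1/N}R^t\,\|y\|_M^2.
\]
Letting $N\to\infty$ and then $t\to0$, we see that $\psi$ is continuous for
the norm of $M$. It therefore extends to a positive functional on $M$,
which is a weak$^*$ limit of normal positive functionals.

The normal positive functionals are given by vectors
$\zeta\in L^2(M)=L^2(X;\ell_2\G)$, whose coefficient functions are
$x\mapsto\ip{g\zeta(x),\zeta(gx)}$. They form a convex set, so by Mazur's
theorem these coefficients approximate any finitely many $\phi_g$ in
$L^1(X)$-norm. Doing this for each $n$ gives vectors $\zeta_n$ such that
$\|\zeta_n(x)\|\to1$ in measure on $U$, and
$\|g\zeta_n(x)-\zeta_n(gx)\|\to0$ in measure on $U\cap E_g$ for all $g$.
After normalization, $|\zeta_n(x)|^2\in\PP(\G)$ is almost equivariant.
So $U$ is amenable, contrary to the choice of $U_0$.
\hspace*{\fill}$\Box$

\section{Proof of Theorem}
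We first check that $X=\widehat\Lambda$ is a finite product of admissible
groups. The dual of $\Z^2$ is $\R^2/\Z^2$, and the dual of $\Q^n$ is
$(\R^n\times\overline{\Z}^n)/\Z^n$, where the bar denotes profinite completion.

In case (2), $\Lambda$ is a direct sum of spaces of harmonic polynomials of
positive degree, which are absolutely irreducible of odd dimension at least $3$.
Let $E$ be the $F$-linear dual of one summand, and let $L\subset E$ be a
$\G$-invariant $\OO_F$-lattice. The Pontryagin dual of the summand is
\[
(E\otimes_F\mathbb A_F)/E=(V\times V_c\times\overline L)/L.
\]
Here $V$ is the completion of $E$ at the indefinite place, and $V_c$ is the
product of its completions at the other real places. The group $\G$ is
bounded on $V_c$, so it preserves a suitable metric on
$Y=V_c\times\overline L$. The lattice $L$ embeds in $V$, and it is dense in
$Y$ by strong approximation for the additive group.

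In all cases $\G$ is a discrete subgroup of $\SL(2,\R)$ or of
$\SO(2,1)\cong\PGL(2,\R)$, and $V$ is the space of real binary forms of some
degree $k\geq1$. Let $W\subset V$ be a subspace with basis $p_1,\ldots,p_e$,
where $1\leq e\leq k$. The Wronskian
\[
\det\bigl(\partial_1^{e-\alpha}\partial_2^{\alpha-1}p_\beta
\bigr)_{\alpha,\beta=1}^e
\]
is a non-zero form of degree $e(k+1-e)>0$. Its roots in $\Pj^1(\mathbb C)$
depend only on $W$, continuously and equivariantly.
Replace each real root by its point mass, replace each other root by the
harmonic measure on $\Pj^1(\R)$ seen from it, and average.
This gives a continuous equivariant map from $\Gr(V)$ to the probability
measures on $\Pj^1(\R)$. The $\G$-space $\Pj^1(\R)$ is amenable
\cite[Section 5.4]{bo}, and integrating its maps $\mu_n$ proves (A1).
For $\Pj(V)$ and $\G=\SL(2,\Z)$, amenability was shown in \cite{jv}.

For (A2), let $\varrho(g)$ be the norm of a $2\times2$ matrix of determinant
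$\pm1$ representing $g$. In a suitable Euclidean structure, the singular
values of $g$ on $V$ are $\varrho^k,\varrho^{k-2},\ldots,\varrho^{-k}$.
Thus $J(g)\geq\|g\|=\varrho(g)^k$. The element $g$ moves the base point of
the hyperbolic plane by $2\log\varrho(g)$, so comparing areas gives
$\#\{g\in\G:\varrho(g)\leq R\}=O(R^2)$. This proves (A2) when $k\geq2$.
When $k=1$, either $Y=0$ or we are in case (3). In that case
$\sum_g\varrho(g)^{-1-t}<\infty$ for all $t>0$, by the definition of the
critical exponent.

Now put $A=L^\infty(X)$ and $M=A\rtimes\G\cong\LL(\Lambda\rtimes\G)$.
The group $\G$ is a subgroup of a hyperbolic group, so it is bi-exact
\cite{bo} and weakly amenable \cite{weak}.
For such groups we have the following dichotomy
\cite[Theorem 1.4]{pv}, whose version for commutants goes back to
\cite{kurosh}. \emph{If $z\in M$ is a projection and $N\subset zMz$ is an
amenable subalgebra, then either the normalizer of $N$ in $zMz$ generates an
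amenable algebra, or a corner of $N$ embeds into $A$ inside $M$ in the sense
of Popa \cite{popa}.}

Suppose that $N\subset M$ is diffuse and $P=N'\cap M$ is not amenable.
We may assume that $N$ is abelian. Choose a non-zero central projection
$z\in P$ such that $Pz$ has no amenable direct summand, and apply the
dichotomy to $Nz$. We get projections $e\in Nz$ and $p\in A$, a normal unital
$*$-homomorphism $\theta\colon Ne\to Ap$, and a non-zero partial isometry
$v\in eMp$ with $yv=v\theta(y)$ for $y\in Ne$.
Then $vv^*\in Pz$, so $v^*Pv$ is not amenable. But $v^*Pv$ commutes with the
diffuse subalgebra $\theta(Ne)\oplus A(1-p)$ of $A$.
This contradicts the Proposition, so $M$ is solid.
\hspace*{\fill}$\Box$

\medskip
Finally, we verify that bi-exactness fails whenever $\G$ is non-amenable
and $\widehat\Lambda=(V\times Y)/L$ as in the Definition, with $Y$ non-discrete.
This covers $\Lambda=\Q^n$, and also $\Lambda=\OO_F^3$ for $F\neq\Q$,
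where $Y=V_c$. If $G=\Lambda\rtimes\G$ were bi-exact, there would be a map
$\mu\colon G\to\PP(G)$ with $\|\mu(sxt)-s\mu(x)\|\to0$ as $x\to\infty$,
for all $s,t\in G$ \cite[Definition 15.1.2]{bo}.
Restricting $\mu$ to $\Lambda$ and pushing its values to $\G$ gives
$\zeta\colon\Lambda\to\PP(\G)$ with
\[
\lim_{\lambda\to\infty}\|\zeta(g\lambda+\lambda_0)-g\zeta(\lambda)\|=0
\qquad(g\in\G,\ \lambda_0\in\Lambda).
\]
Now $\Lambda$ is a cocompact lattice in $V^*\times\widehat Y$.
For $\eta\in\widehat Y$, choose measurably $\lambda(\eta)\in\Lambda$ at
bounded distance from $(0,\eta)$. For fixed $g$, the difference
$\lambda(g\eta)-g\lambda(\eta)$ takes finitely many values.
The probability densities $|\widehat{1_{B_r}}|^2/|B_r|$ on $\widehat Y$ are
$\G$-invariant and bounded by $|B_r|$, so their mass escapes to infinity as
$r\to0$. Averaging $\zeta(\lambda(\eta))$ against them gives asymptotically
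invariant elements of $\PP(\G)$, which is impossible for non-amenable $\G$.

\end{document}
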